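\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\FC}{\mathfrak{C}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\Jb}{\overline{J}}
\newcommand{\Chow}{\mathrm{CH}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\pD}{{}^{\mathfrak p}D}
\newcommand{\pH}{{}^{\mathfrak p}\mathcal{H}}

\begin{document}
\title{Multiplicativity of perverse filtrations over the integers}
\author{Claude}
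\date{Autonomous unpublished manuscript}

\begin{abstract}
Maulik, Shen and Yin proved that the perverse filtration of a dualizable abelian fibration is multiplicative and contains the Chern filtration. Their theorem has rational coefficients and assumes a Fourier vanishing condition.

For compactified Jacobian fibrations, their main class of examples, we prove multiplicativity and ``Perverse $=$ Chern'' with integer coefficients, at the level of relative Chow motives. The key step is a product formula for nested Hilbert schemes. For an arbitrary Ng\^o fibration we prove multiplicativity after inverting an explicit integer, and we show that denominators cannot be avoided in this generality. Finally, we prove that the rational perverse filtration of every dualizable abelian fibration is multiplicative, without the Fourier vanishing.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
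\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}
All varieties are complex, Chow groups have integer coefficients, and $\Lambda$ is a commutative Noetherian ring. Let $\pi:M\to B$ be a flat proper morphism of nonsingular varieties. We write
\[
\beta=\dim B,\qquad K=R\pi_*\Lambda_M,\qquad P_kK={}^{\mathfrak p}\tau_{\le k+\beta}K,
\]
and denote by $P_kH^*(M,\Lambda)$ the image of $H^*(B,P_kK)$. We call the perverse filtration \emph{multiplicative over $\Lambda$} if, for all $k,l$, the cup-product $P_kK\otimes P_lK\to K$ factors through $P_{k+l}K$. This implies $P_k\cup P_l\subset P_{k+l}$ in the cohomology of $M$ and of every fiber.

The main theorem of Maulik--Shen--Yin \cite[Theorem 0.1]{MSY} concerns dualizable abelian fibrations which satisfy a condition (FV), the Fourier vanishing. It says that the perverse filtration is multiplicative over $\BQ$, and that the component $\FF_k$ of the Fourier transform takes values in $P_k$. Both statements lift to rational Chow motives \cite[Theorem 2.6]{MSY}. The proof rests on Chern characters and on the decomposition theorem, so it says nothing about torsion.

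The purpose of this paper is to remove the denominators and the hypothesis (FV) from the multiplicativity theorem.

\subsection{Compactified Jacobians}\label{s:jac}
Let $C\to B$ be a flat projective family of integral curves of arithmetic genus $g\ge1$ with planar singularities, over an irreducible base. Assume that it has a section $p$ through the smooth locus and that the compactified Jacobian $\Jb$ is nonsingular. These are the hypotheses of \cite[Theorem 0.2]{MSY}.

Let $H_k$ be the relative Hilbert scheme of $k$ points. In place of $\FF_k$ we use an integral cycle class
\[
\gamma_k\in\Chow_{\beta+g}(H_k\times_B\Jb),\qquad 0\le k\le 2g.
\]
Over the locus of line bundles it is the Chern class $c_k(\CL^{[k]})$ of the tautological bundle of a universal line bundle $\CL$; see Section \ref{s:statement}.

\begin{thm}\label{A}
For $\pi:\Jb\to B$ as above and every $\Lambda$, in particular for $\Lambda=\BZ$ and $\Lambda=\BF_\ell$, the following hold.
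\begin{enumerate}
\item[(i)] (Multiplicativity) The perverse filtration is multiplicative over $\Lambda$.
\item[(ii)] (Perverse $=$ Chern) We have
\[
P_kH^*(\Jb,\Lambda)=\sum_{j\le k}\gamma_j\big(H^*(H_j,\Lambda)\big).
\]
\end{enumerate}
\end{thm}

Both statements are realizations of identities between integral Chow correspondences; see Theorem \ref{main}. In particular, the integral Chow ring of $\Jb$ carries a multiplicative filtration by direct summands, whose $k$-th step is isomorphic to $\Chow^*$ of the relative Hilbert scheme of $k$ points on $C\setminus p$. Restricting (i) to a fiber gives the integral form of \cite[Theorem 0.7]{MSY} for a single curve.

\subsection{Ng\^o fibrations}\label{s:ngo}
Let $\pi:M\to B$ be a flat projective morphism of nonsingular varieties with connected fibers of dimension $g$. Let $G\to B$ be a smooth separated commutative group scheme of finite type with connected fibers, acting on $M$ with affine stabilizers. Write $A_b$ for the maximal abelian quotient of $G_b$, and $\delta(b)=g-\dim A_b$. We call $\pi$ a \emph{Ng\^o fibration} if it is $\delta$-regular in the sense of \cite{Ngo}:
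\begin{equation}\label{delta}
\mathrm{codim}_B\{b\mid \delta(b)\ge j\}\ge j\quad\text{for all } j.
\end{equation}
Compactified Jacobian fibrations and Hitchin systems are the standard examples. The first Chern class $\theta$ of a relatively ample line bundle induces a polarization of each $A_b$ (Section \ref{s:abelian}); let $d(b)$ be its Euler characteristic. We set
\[
N=\mathrm{lcm}\{\,\delta(b)!\,d(b)\mid b\in B\,\}.
\]

\begin{thm}\label{B}
Let $\pi:M\to B$ be a Ng\^o fibration, and assume that $N$ is invertible in $\Lambda$.
\begin{enumerate}
\item[(i)] (Multiplicativity) The perverse filtration is multiplicative over $\Lambda$.
\item[(ii)] (Perverse $\supset$ Chern) Every class in $H^{2m}(M,\Lambda)$ pulled back from $[M/G]$, such as $c_m$ of an equivariant vector bundle, lies in $P_m$.
\end{enumerate}
If $M$ is a nonsingular compactified Jacobian, of any degree, of a family of integral locally planar curves, then (i) and (ii) hold for every $\Lambda$. The family need not have a section.
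\end{thm}

Some primes must be excluded in general: multiplicativity over $\BF_2$ fails for an elliptic Enriques surface (Section \ref{s:enriques}).

\subsection{Dualizable abelian fibrations}
Our last result holds for all dualizable abelian fibrations in the sense of \cite[Section 1.4]{MSY}. It assumes neither (FV) nor $\delta$-regularity.

\begin{thm}\label{C}
Let $\pi:M\to B$ be a dualizable abelian fibration of relative dimension $g$, with dual $M^\vee$ and Fourier transform $\FF$.
\begin{enumerate}
\item[(i)] (Multiplicativity) The perverse filtration is multiplicative over $\BQ$.
\item[(ii)] (Leading terms) The subspace $P_kH^i(M,\BQ)$ is the image of the projection
\[
\FF\big(H^{\ge i+2g-2k}(M^\vee,\BQ)\big)\cap H^{\ge i}(M,\BQ)\to H^i(M,\BQ).
\]
\end{enumerate}
\end{thm}

The ideal statement would be multiplicativity over $\BZ$ for every dualizable abelian fibration. We neither prove nor disprove it. We also do not know whether the factorials in $N$ are needed, or whether the inclusion $\mathrm{Im}(\FF_k)\subset P_k$ and the Chow-theoretic multiplicativity hold without (FV).

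\subsection{Relations to other work}
The theory of \cite{MSY} has been extended to reduced curves \cite{BMSY}, to compactified Pryms \cite{Yu,La}, and to toroidal fibrations \cite{BFIM}; see also the survey \cite{MSY2}. These works use rational coefficients and go through the Fourier vanishing.

The closest result to Theorem \ref{B} is due to Wang--Wang--Yu \cite{WWY}. They prove multiplicativity over $\BQ$ for rationally smooth Ng\^o fibrations with $\dim M=2\dim B$, without any duality. The obstruction argument of Section \ref{s:obstruction} follows their strategy. Their inputs include the decomposition theorem, relative Hard Lefschetz, and Ng\^o's freeness theorem, and our contribution is to replace these by statements valid over $\Lambda$. The commutator of a polarization with the homology of $G$, which we use for freeness, appears in \cite{dCKS}.

Over $\BQ$, the perverse filtration of $\Jb$ was related to Hilbert schemes by Maulik--Yun \cite{MY}, Migliorini--Shende \cite{MiS}, and Rennemo \cite{Re}, who used nested Hilbert schemes as correspondences. For smooth curves, Moonen--Polishchuk \cite{MP} used symmetric powers to study the integral motive of the Jacobian with its Pontryagin product. Lemma \ref{dold} is Dold's splitting argument \cite{Do}. The main new ingredient for Theorem \ref{A} is Proposition \ref{product}, which is similar in spirit to the stability theorem of Li--Qin--Wang \cite{LQW} for surfaces.

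\subsection{Outline of paper}
Section \ref{S1} proves the product formula. Section \ref{S2} deduces the motivic form of Theorem \ref{A}. Sections \ref{S3} and \ref{S4} prove Theorems \ref{B} and \ref{C}; the latter can be read independently.

\section{Nested Hilbert schemes}\label{S1}

\subsection{Overview and setup}
In this section we study the transfer correspondences between the $H_k$ and bound their products. We keep the hypotheses of Section \ref{s:jac} and use three known facts.
\begin{enumerate}
\item[(a)] The morphisms $H_n\to B$ and $\Jb\to B$ are flat and projective, with integral fibers of dimensions $n$ and $g$ \cite{AIK}.
\item[(b)] For $n\ge 2g-1$, the Abel--Jacobi map $a_n:H_n\to\Jb$, $W\mapsto I_W(np)$, is the projectivization of a vector bundle of rank $n-g+1$ with fibers $\Hom(I_W,\CO_{C_b})$ \cite{AK}.
\item[(c)] The $\delta$-invariants $\delta(b)$ of the curves $C_b$ satisfy \eqref{delta}; see \cite[Lemma 4.1]{MS} and \cite[Section 3.3]{MSY}. In particular the general curve is smooth.
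\end{enumerate}
The map $(W,W')\mapsto W+W'$, defined on pairs of disjoint subschemes, is \'etale. Taking $W'$ of large length in the smooth locus, we see from (b) that every $H_n$ is nonsingular. Adding $p$ embeds $H_{n-1}$ in $H_n$ as a divisor. We denote its class by $\zeta_n$ and its complement by $H_n^\circ$.

We use relative Chow motives as in \cite{CH} and \cite[Section 2.2]{MSY}, with integer coefficients. For $Y$ nonsingular and proper over $B$, and any $B$-scheme $X$ of finite type, we set
\[
\Corr^d(X,Y)=\Chow_{\dim Y-d}(X\times_BY).
\]
Such a class can be composed with correspondences out of $Y$. Two such classes have a product
\[
\alpha\cdot\alpha'=\Delta_Y^!(\alpha\times\alpha')\in\Corr^{d+d'}(X\times_BX',Y),
\]
which is $[\Delta^{\mathrm{sm}}_{Y/B}]\circ(\alpha\times\alpha')$ in the notation of \cite{MSY}. The realization of correspondences and binary correspondences as morphisms of sheaves uses only cycle classes, adjunction, base change, and Poincar\'e duality. It is therefore defined over $\Lambda$.

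\subsection{Dimension bounds}

\begin{lem}\label{punctual}
Let $D\subset C_b$ be a finite set, and let $\Pi$ be the locus of subschemes of length $m$ supported on $D$. Then $\dim\Pi\le\delta(b)$. If $m\ge1$, then also $\dim\Pi\le m-1$.
\end{lem}

\begin{proof}
The second bound follows from (a). For the first, enlarge $D$ to contain the singular points. Let $U$ be the variety of effective divisors of degree $g-\delta(b)$ on $C_b\setminus D$ which have $h^0=1$ on the normalization. It has dimension $g-\delta(b)$. So it suffices to show that the Abel--Jacobi map $\Pi\times U\to\Jb_b$ has countable fibers.

Fix $(W_1,W_1')$, and let $(W_2,W_2')$ lie in the same fiber. Then $I_{W_2+W_2'}=fI_{W_1+W_1'}$ for a rational function $f$. On the normalization, $\mathrm{div}(f)=W_2'-W_1'+E$ with $E$ supported over $D$. There are countably many such $E$. Each determines $W_2'$ because $h^0=1$, hence $f$ up to a scalar, hence $W_2$.
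\end{proof}

Let $X$ be a $B$-scheme of finite type. Let $D\subset X\times_BC$ be a closed subset which is finite over $X$ and contains the singular points of the fibers. Set
\[
\Pi_m=\{(x,W)\mid W\text{ is supported on }D_x\}\subset X\times_BH_m.
\]
Lemma \ref{punctual} and (c) give
\begin{equation}\label{dimPi}
\dim\Pi_m\le\beta+k\quad\text{if the fibers of $X\to B$ have dimension $\le k$}.
\end{equation}

\begin{lem}\label{nested}
The locus of pairs $Z\subset W$ in $H_k\times_BH_n$ lying on singular curves has dimension $\le\beta+n-1$. Its intersection with $\{p\in W\}$ has dimension $\le\beta+n-2$.
\end{lem}

\begin{proof}
If $Z$ avoids the singular points, then $W$ determines $Z$ up to finitely many choices. The bounds then follow from (a), applied to $H_n$ and $H_{n-1}$.

Otherwise let $m\ge1$ be the length of the part of $W$ at the singular points. This part, together with $b$, depends on at most $\beta$ parameters by \eqref{dimPi}. The part of $Z$ at the singular points adds at most $m-1$ parameters. The rest of $W$ adds $n-m$, or $n-m-1$ if $p\in W$, and it determines the rest of $Z$ up to finitely many choices.
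\end{proof}

\subsection{Transfers}
For $0\le k\le n$, let $\Gamma_{k,n}\subset H_k\times_BH_n$ be the closure of the locus of pairs $Z\subset W$ on smooth curves. It is a variety of dimension $\beta+n$. We set
\[
t_{k,n}=[\Gamma_{k,n}]:h(H_k)\to h(H_n),
\]
and $t_{k,n}=0$ for other $k$. Let $r:h(H_n)\to h(H_{n-1})$ be the restriction. Its transpose is the Gysin map $s:h(H_{n-1})(-1)\to h(H_n)$, and $s\circ r=\zeta_n$. We have
\begin{equation}\label{rel}
t_{k,n}\circ t_{m,k}\in\BZ\, t_{m,n},\qquad r\circ t_{k,n}=t_{k,n-1}+t_{k-1,n-1}\circ r.
\end{equation}
Indeed, the first composition is a cycle of dimension $\beta+n$ supported on nested pairs, so Lemma \ref{nested} applies. The second is the divisor cut out on $\Gamma_{k,n}$ by the condition $p\in W$. By Lemma \ref{nested} it can be computed on smooth curves, where it is the sum of the divisors $\{p\in W-Z\}$ and $\{p\in Z\}$.

\begin{lem}\label{dold}
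Each $r:h(H_n)\to h(H_{n-1})$ is split surjective. If $R_n$ denotes its kernel, with $R_0=h(B)$, then
\[
(t_{m,n})_m:\bigoplus_{m\le n}R_m\to h(H_n)
\]
is an isomorphism.
\end{lem}

\begin{proof}
By \eqref{rel} we have $r\circ t_{m,n}=t_{m,n-1}$ on $R_m$. By induction on $n$, the composition $\bigoplus_{m<n}R_m\to h(H_n)\to h(H_{n-1})$ is then an isomorphism. Both claims follow.
\end{proof}

Let $F_k\subset h(H_n)$ be the summand $\bigoplus_{m\le k}R_m$. By \eqref{rel}, $t_{k,n}$ factors through $F_k$, and
\begin{equation}\label{Fk}
r^{n-k}:F_k\xrightarrow{\ \simeq\ }h(H_k).
\end{equation}

\subsection{Local cycles}
Fix $n$ and a pair $(X,D)$ as above. We now single out the cycles on $X\times_BH_n$ which depend only on the part of $W$ supported on $D$.

Let $S_m\subset X\times_BH_n$ be the locus where this part has length $m$. The union $S_{\ge m}$ is closed, as it is the image of the space of triples $(x,W_0\subset W)$ with $(x,W_0)\in\Pi_m$. Consider the open subset
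\[
\Omega_m=\{(x,W_0,W')\mid W'\cap(W_0\cup D_x)=\emptyset\}\subset X\times_BH_m\times_BH_{n-m}.
\]
The sum map $u:\Omega_m\to X\times_BH_n$ is \'etale. The projection $q:\Omega_m\to X\times_BH_m$ is smooth and surjective, with irreducible fibers. We have $u^{-1}(S_m)=q^{-1}(\Pi_m)$. This set maps bijectively to $S_m$, hence isomorphically for the reduced structures. We obtain a smooth surjection with irreducible fibers
\[
\rho_m:S_m\to\Pi_m.
\]

Fix also a vector bundle $V$ on $X$, and let $E_m$ be the total space of $V\oplus T_{H_m}$ on $X\times_BH_m$. Here $T_{H_m}$ is the absolute tangent bundle. Differentiation gives a surjection of bundles $u^*E_n\to q^*E_m$, and so maps of total spaces
\[
E_n\xleftarrow{\ \tilde u\ }u^*E_n\xrightarrow{\ \tilde q\ }E_m
\]
with the same properties as $u$ and $q$. They induce $\tilde\rho_m:E_n|_{S_m}\to E_m|_{\Pi_m}$.

We call a constructible subset $A\subset E_n$ \emph{local} if, for every $m$, its part over $S_m$ is a union of fibers of $\tilde\rho_m$. Equivalently, $\tilde u^{-1}(A)$ is a union of fibers of $\tilde q$ for every $m$; the reason is that changing $W'$ and its tangent vector does not affect the part along $D$. A subset of $X\times_BH_n$ is local if its preimage in $E_n$ is. A cycle is local if all its components are.

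\begin{lem}\label{local}
\begin{enumerate}
\item[(i)] The closure of a local set is local. The irreducible components of a closed local set are local.
\item[(ii)] Let $Y\subset X\times_BH_n$ be closed and local, and let $c$ be a local cycle on $E_n|_Y$. Then the intersection of $c$ with the zero section is represented in $\Chow_*(Y)$ by a local cycle.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The maps $\tilde u$ and $\tilde q$ are open, so taking preimages commutes with taking closures. This proves the first claim. Every component of a closed local set is the closure of a component of its part over some $S_m$. The latter component is local, since $\tilde\rho_m$ is open with irreducible fibers.

(ii) Write $\mathrm{pr}$ for the bundle projections. We show that $c$ is rationally equivalent on $E_n|_Y$ to $\mathrm{pr}^*$ of a local cycle. We use descending induction on the largest $m$ such that $c$ lies over $S_{\ge m}$.

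We have $Y\cap S_m=\rho_m^{-1}(Y_m)$ for a closed subset $Y_m\subset\Pi_m$. Over $S_m$, the cycle $c$ equals $\tilde\rho_m^*c_m$ for a cycle $c_m$ on $E_m|_{Y_m}$. By \cite[Theorem 3.3]{Ful},
\[
c_m=\mathrm{pr}^*y+\sum_i\mathrm{div}(f_i),
\]
where $y$ is a cycle on $Y_m$ and $f_i$ is a rational function on a subvariety $T_i\subset E_m|_{Y_m}$. Let $\overline y$ and $\overline T_i$ be the closures of $\rho_m^*y$ and $\tilde\rho_m^{-1}(T_i)$. They are local by (i). Regard $f_i$ as a function on $\overline T_i$. Then
\[
c-\mathrm{pr}^*\overline y-\sum_i\mathrm{div}_{\overline T_i}(f_i)
\]
lies over $S_{\ge m+1}$. Each of its components is a component of $c$, or a prime divisor of some $\overline T_i$ lying over $S_{\ge m+1}$. Such a divisor is a component of the closed local set $\overline T_i\cap E_n|_{S_{\ge m+1}}$. So the new cycle is local by (i), and the induction applies.
\end{proof}

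The transfers are compatible with the maps $u$ and $q$. Consider triples $(Z,W_0,W')$ of lengths $k,m,n-m$, with $W'$ in the smooth locus and disjoint from $Z$ and $W_0$. On the space of such triples we have an equality of closed subschemes
\begin{equation}\label{fact}
\{(Z,W_0+W')\in\Gamma_{k,n}\}=\{(Z,W_0)\in\Gamma_{k,m}\},
\end{equation}
where $\Gamma_{k,m}=\emptyset$ for $m<k$. This is clear on smooth curves, and closures commute with smooth pullback.

\begin{lem}\label{span}
Every local cycle of dimension $\beta+n$ on $X\times_BH_n$ is rationally equivalent to $\sum_{m\le n}t_{m,n}\circ\xi_m$, where $\xi_m$ is a cycle of dimension $\beta+m$ on $\Pi_m$.
\end{lem}

\begin{proof}
A local subvariety $A$ of dimension $\beta+n$ is the closure of $\rho_m^{-1}(\xi)$, for some $m$ and some subvariety $\xi\subset\Pi_m$ of dimension $\beta+m$. By descending induction on $m$, it suffices to show that $t_{m,n}\circ[\xi]-[A]$ is represented by a local cycle on $S_{\ge m+1}$.

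We apply the constructions above with $\xi$ in place of $X$, with the pullback of $D$, and with $V$ the pullback of $T_{H_m}$ to $\xi$. The class $t_{m,n}\circ[\xi]$ is the pushforward of the refined class $\Delta_{H_m}^![\xi\times\Gamma_{m,n}]$ on
\[
Y=\xi\times_{H_m}\Gamma_{m,n}\subset\xi\times_BH_n.
\]
The normal cone of $Y$ in $\xi\times\Gamma_{m,n}$ lies in $V|_Y$. The refined class is the intersection of its preimage in $E_n|_Y$ with the zero section. By \eqref{fact}, and since normal cones commute with smooth pullback, both $Y$ and this preimage are local. So the refined class is a local cycle on $Y$ by Lemma \ref{local}.

Now $Y$ lies over $S_{\ge m}$. Its open part over $S_m$ maps isomorphically onto $\rho_m^{-1}(\xi)$. Along this part $\Gamma_{m,n}\to H_m$ is smooth, by \eqref{fact} with $k=m$, so this part occurs with multiplicity one. All other components lie over $S_{\ge m+1}$, and their images in $X\times_BH_n$ are local.
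\end{proof}

\subsection{The product formula}

\begin{prop}\label{product}
For $k,l\le n$ there are classes $\xi_m\in\Corr^0(H_k\times_BH_l,H_m)$ such that
\[
t_{k,n}\cdot t_{l,n}=\sum_{m\le k+l}t_{m,n}\circ\xi_m.
\]
\end{prop}

\begin{proof}
Take $X=H_k\times_BH_l$ and $V=0$. For $x=(Z_1,Z_2)$, let $D_x$ consist of the singular points and the supports of $Z_1$ and $Z_2$. The normal cone of $\Gamma_{k,n}\times_{H_n}\Gamma_{l,n}$ in $\Gamma_{k,n}\times\Gamma_{l,n}$ is a closed subscheme $\mathcal C_n\subset E_n$. By definition, $t_{k,n}\cdot t_{l,n}$ is its intersection with the zero section.

We claim that $\tilde u^{-1}(\mathcal C_n)=\tilde q^{-1}(\mathcal C_m)$ for every $m$. Near a point of $\Omega_m$, the variety $H_n$ is \'etale locally $H_m\times\mathbb A^{n-m}$. By \eqref{fact}, the embedding which defines $\mathcal C_n$ is then the product of the embedding which defines $\mathcal C_m$ with the diagonal of $\mathbb A^{n-m}$. Its normal cone is $\mathcal C_m\times T\mathbb A^{n-m}$, which proves the claim.

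Thus $[\mathcal C_n]$ is a local cycle. By Lemmas \ref{local} and \ref{span}, the product equals $\sum_mt_{m,n}\circ\xi_m$ with $\xi_m$ of dimension $\beta+m$ on $\Pi_m$. Since $\dim\Pi_m\le\beta+k+l$ by \eqref{dimPi}, we have $\xi_m=0$ for $m>k+l$.
\end{proof}

\section{Multiplicativity and perversity over the integers}\label{S2}

\subsection{Overview}
We descend the filtration $F_\bullet$ along the Abel--Jacobi map and identify the result with the perverse filtration. Neither the decomposition theorem nor a support theorem is used. In this section $n=2g$ and $\zeta=\zeta_n$.

\subsection{Statement of the main theorem}\label{s:statement}
By (b), $H_{n-1}\subset H_n$ is a hyperplane subbundle of a $\mathbb P^g$-bundle over $\Jb$. Hence
\[
h(H_n)=\bigoplus_{i=0}^g\zeta^i\,a_n^*h(\Jb)(-i),
\]
and the image of $s$ is the sum of the terms with $i\ge1$. Let $\kappa:h(H_n)\to h(\Jb)$ be the projection to the term $i=0$. Then
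\begin{equation}\label{kappa}
\kappa\circ a_n^*=1,\qquad\kappa\circ\zeta=0,\qquad 1-a_n^*\circ\kappa=\zeta\circ\lambda
\end{equation}
for some correspondence $\lambda$. Since $a_n^*$ preserves products, \eqref{kappa} shows that $\kappa$ does too. We define
\[
\gamma_k=\kappa\circ t_{k,n}:h(H_k)\to h(\Jb).
\]

To identify $\gamma_k$ with a Chern class, let $J\subset\Jb$ be the locus of line bundles. Let $\CL$ be the line bundle on $C\times_BJ$ which is trivial along $p$ and restricts to $L^\vee(np)$ over $L\in J$. Over $J$, the condition $Z\subset W$ is the vanishing of a section of the rank $k$ bundle $\CO(W)^{[k]}$ with fibers $H^0(\CO(W)|_Z)$. By Lemma \ref{nested}, the zero scheme has cycle $t_{k,n}$. On $H_n^\circ$, the bundle $\CO(W)$ is the pullback of $\CL$. So $\gamma_k$ restricts to $c_k(\CL^{[k]})$ on $H_k\times_BJ$.

By the transpose of Lemma \ref{dold}, the map $s:h(H_{k-1})(-1)\to h(H_k)$ is split injective. We write $h(H_k^\circ)$ for its cokernel; its Chow groups are those of $H_k^\circ$.

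\begin{thm}\label{main}
There are projectors $\Fp_k\in\Corr^0(\Jb,\Jb)$ with integer coefficients, with $\Fp_k=1$ for $k\ge2g$, which have the following properties. Write $\Fq_{k+1}=1-\Fp_k$ and $P_kh(\Jb)=(\Jb,\Fp_k,0)$.
\begin{enumerate}
\item[(i)] (Filtration) We have $\Fp_l\circ\Fp_k=\Fp_k$ for $k\le l$. For $0\le k\le 2g$, the Abel--Jacobi map induces an isomorphism $P_kh(\Jb)\simeq h(H_k^\circ)$.
\item[(ii)] (Realization) For every $\Lambda$, the inclusion $P_kh(\Jb)\to h(\Jb)$ realizes to $P_kK\to K$.
\item[(iii)] (Multiplicativity) For all $k,l$,
\[
\Fq_{k+l+1}\circ[\Delta^{\mathrm{sm}}_{\Jb/B}]\circ(\Fp_k\times\Fp_l)=0\in\Chow_{\beta+g}(\Jb\times_B\Jb\times_B\Jb).
\]
\item[(iv)] (Perverse $=$ Chern) We have $\Fq_{k+1}\circ\gamma_j=0$ for $j\le k$, and
\[
(\gamma_j)_j:\bigoplus_{j\le k}h(H_j)\to P_kh(\Jb)
\]
is split surjective.
\end{enumerate}
\end{thm}

Theorem \ref{A} follows by taking realizations.

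\subsection{Proofs}

\subsubsection{Filtration and Perverse $=$ Chern}
Let $\psi\in\Chow^1(B)$ be the first Chern class of the normal bundle of $p$. It is nilpotent and commutes with all correspondences. We write $\equiv$ for equality modulo multiples of $\psi$; a morphism congruent to an isomorphism is an isomorphism. The divisor $\zeta_k$ is the restriction of the universal subscheme to $p$, and the universal subscheme of $H_k$ restricts on $H_{k-1}$ to that of $H_{k-1}$ plus $p$. Hence $\zeta_k|_{H_{k-1}}=\zeta_{k-1}+\psi$, and
\begin{equation}\label{comm}
r^{n-k}\circ\zeta\equiv\zeta_k\circ r^{n-k}=s\circ r^{n-k+1}.
\end{equation}

Fix $0\le k\le n$. Let $\varpi:h(H_k)\to h(H_k^\circ)$ be the projection, $\sigma$ a section of $\varpi$, and $\tau_k:h(H_k)\to F_k$ the inverse of \eqref{Fk}. Put
\[
\phi=\kappa\tau_k\sigma:h(H_k^\circ)\to h(\Jb).
\]
Since $a_k^*=r^{n-k}a_n^*$, equations \eqref{kappa} and \eqref{comm} give
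\[
\varpi a_k^*\phi=\varpi r^{n-k}(1-\zeta\lambda)\tau_k\sigma\equiv1.
\]
We may therefore define a projector
\[
\Fp_k=\phi\circ(\varpi a_k^*\phi)^{-1}\circ\varpi a_k^*,
\]
and $\varpi a_k^*$ maps its image isomorphically onto $h(H_k^\circ)$.

We claim that $\kappa|_{F_k}$ factors through $\phi$. The class $\zeta$ equals $t_{1,n}\circ[p]$, where $[p]\in\Corr^1(B,H_1)$. By Proposition \ref{product}, multiplication by $\zeta$ thus maps $F_{k-1}(-1)$ to $F_k$. Consider
\[
(\zeta\tau_{k-1},\ \tau_k\sigma):h(H_{k-1})(-1)\oplus h(H_k^\circ)\to F_k.
\]
By \eqref{comm}, its composition with \eqref{Fk} is congruent to the isomorphism $(s,\sigma)$. So it is an isomorphism. As $\kappa\zeta=0$, the claim follows.

The claim gives $\Fp_k\gamma_j=\gamma_j$ for $j\le k$. Conversely, $\phi$ factors through $(\gamma_j)_{j\le k}$ by the definition of $F_k$, and hence so does $\Fp_k$. This proves (iv), and also $\Fp_l\Fp_k=\Fp_k$ for $k\le l$. For $k=n$ the claim gives $\Fp_n\kappa=\kappa$, so $\Fp_n=1$.

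\subsubsection{Multiplicativity}
Since $\kappa$ preserves products, Proposition \ref{product} gives
\[
\gamma_i\cdot\gamma_j=\sum_{m\le i+j}\gamma_m\circ\xi_m.
\]
For $i\le k$ and $j\le l$, the right-hand side is killed by $\Fq_{k+l+1}$. By (iv), $\Fp_k$ and $\Fp_l$ factor through these $\gamma_i$ and $\gamma_j$. This proves (iii).

\subsubsection{Realization}
Let $f_m:H_m^\circ\to B$ be the projection. The localization triangles for $H_{m-1}\subset H_m$ show that $h(H_m^\circ)$ realizes to $Rf_{m*}\Lambda$ and that $R_m$ realizes to $Rf_{m!}\Lambda$. We claim that
\begin{equation}\label{artin}
Rf_{m*}\Lambda\in\pD^{\le\beta+m},\qquad Rf_{m!}\Lambda\in\pD^{\ge\beta+m}.
\end{equation}
Factor $f_m$ through the Hilbert--Chow map $H_m^\circ\to\mathrm{Sym}_B^m(C\setminus p)$. This map is proper. It is also semismall: pairs of subschemes with the same support form a set of dimension $\le\beta+m$, by \eqref{dimPi} with $X=H_m$. Its target is affine over $B$, because $p$ is relatively ample. So \eqref{artin} holds over every field by Artin vanishing \cite[Section 4.1]{BBD}. For $\Lambda=\BZ$, the stalks and costalks are perfect complexes whose formation commutes with change of coefficients. The bounds over all prime fields therefore give the bounds over every $\Lambda$.

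By (i), the realization of $P_kh(\Jb)$ lies in $\pD^{\le\beta+k}$. The map $\Fq_{k+1}\kappa$ from $h(H_n)$ to the image of $\Fq_{k+1}$ is split surjective and vanishes on $F_k$. So this image is a summand of $\bigoplus_{m>k}R_m$, and its realization lies in $\pD^{>\beta+k}$. This proves (ii) and completes the proof of Theorem \ref{main}.\qed

\section{Ng\^o fibrations}\label{S3}

\subsection{Overview}
We prove Theorem \ref{B}. We first split off the cohomology of $A_b$ near each point $b$, and bound the stalks and costalks of what remains. These bounds kill the obstructions to multiplicativity.

Let $\CV$ be the sheaf of holomorphic sections of the kernel of $\exp:\mathrm{Lie}(G)\to G$. It is the integral form of Ng\^o's Tate module: it is constructible, with stalks $H_1(G_b,\BZ)$. Fix a Whitney stratification of $B$ with connected strata, adapted to $R\pi_*\BZ$, $\CV$, and $\delta$. For a stratum $i:Z\to B$ of codimension $c$ we have $\delta|_Z\le c$, and
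\begin{equation}\label{basic}
K\in D^{\le2g},\qquad i^!K\in D^{\ge2c}.
\end{equation}
The second bound holds because the costalk of $K$ at a point $b$ is $H_{2g+2\beta-*}(M_b,\Lambda)$. For a complex $F$ we write $\Gr_kF=\pH^{k+\beta}(F)[-k-\beta]$.

\subsection{Removing the abelian part}\label{s:abelian}
Pulling back $\theta$ along an orbit map $G_b\to M_b$ gives an alternating form on $\CV_b$. It does not depend on the orbit, since $M_b$ is connected. By Borel's fixed point theorem, some orbit map factors through a finite map $A_b\to M_b$. So the form comes from a polarization of $A_b$, and its Pfaffian on $H_1(A_b,\BZ)$ is $\pm d(b)$. In particular $d(b)$ is constant on strata, and $N$ is finite. Put $R=\BZ[1/N]$.

On a small neighborhood $U$ of $b$, each $v\in\CV_b$ defines a circle action on $M_U$ over $U$. This gives a derivation $\iota_v:K_U\to K_U[-1]$, and together these give an action of $\wedge\CV_b$. Choose a submodule $V_0\subset\CV_b\otimes R$ mapping isomorphically to $H_1(A_b,R)$, with a basis $(v_i)$. The form on $V_0$ is perfect. So the span of the classes $\iota_v\theta\in H^1(M_U,R)$, for $v\in V_0$, has a basis $(\epsilon_j)$ with
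\[
\iota_{v_i}\epsilon_j+\epsilon_j\iota_{v_i}=\delta_{ij}
\]
as operators on $K_U$. The $\epsilon_j$ anticommute and square to zero, and so do the $\iota_{v_i}$. Let $K'$ be the image of the idempotent $\prod_i\iota_{v_i}\epsilon_i$. The Clifford relations give
\begin{equation}\label{cliff}
K_U\simeq\bigoplus_a\wedge^aV_0^\vee\otimes K'[-a],
\end{equation}
with $V_0$ acting by contraction.

Let $\theta_0\in\wedge^2V_0^\vee$ be the form on $V_0$, viewed as a quadratic expression in the $\epsilon_j$. The class $\theta'=\theta-\theta_0$ is killed by all $\iota_{v_i}$. It therefore commutes with the Clifford action and acts on $K'$. By \eqref{basic} and \eqref{cliff}, for the stratum through $b$ we have
\begin{equation}\label{basic2}
K'\in D^{\le2\delta(b)},\qquad i^!K'\in D^{\ge2c}.
\end{equation}

\subsection{Stalks and costalks}
We call a pair $(F,\ \eta:F\to F[2])$ \emph{Lefschetz} if $\eta^h:\pH^{-h}F\to\pH^hF$ is an isomorphism for all $h>0$. Deligne's criterion \cite{De} is valid for any $t$-structure, and shows that such a bounded $F$ is the direct sum of its shifted perverse cohomology sheaves.

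\begin{lem}\label{extend}
Let $i:Z\to U$ be a closed stratum with open complement $j$. Let $F$ be a bounded constructible complex with $i^*F\in\pD^{\le0}$ and $i^!F\in\pD^{\ge0}$. If the restriction of $(F,\eta)$ to $U\setminus Z$ is Lefschetz, then so is $(F,\eta)$.
\end{lem}

\begin{proof}
Put $I_h=j_{!*}\pH^h(j^*F)$, so that $i^*I_h\in\pD^{\le-1}$ and $i^!I_h\in\pD^{\ge1}$. For $h>0$ we then have
\[
\Hom(i^*I_{-h}[h],\,i^!F[1])=0=\Hom(i^*F,\,i^!I_h[1-h]).
\]
So the inclusions and projections of a splitting of $j^*F$ extend to maps
\[
\alpha_h:I_{-h}[h]\to F,\qquad\alpha'_h:F\to I_h[-h].
\]
The map $\alpha'_h\eta^h\alpha_h:I_{-h}\to I_h$ is an isomorphism off $Z$, hence an isomorphism. Thus the composition
\[
\bigoplus_{h>0}\big(I_{-h}[h]\oplus I_{-h}[-h]\big)\xrightarrow{(\alpha_h,\ \eta^h\alpha_h)}F\xrightarrow{(\alpha'_h\eta^h,\ \alpha'_h)}\bigoplus_{h>0}\big(I_h[h]\oplus I_h[-h]\big)
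\]
is an isomorphism on perverse cohomology, and its source is a summand of $F$. The complementary summand is perverse off $Z$. It is perverse on $U$ by the hypotheses on $i^*F$ and $i^!F$. Hence $\alpha_h$ and $\eta^h\alpha_h$ identify $I_{-h}$ with $\pH^{-h}F$ and $\pH^hF$.
\end{proof}

\begin{lem}\label{lef}
For every $b$ and every choice of $V_0$, the pair $(K'[\beta+\delta(b)],\theta')$ is Lefschetz near $b$.
\end{lem}

\begin{proof}
We use induction on the codimension $c$ of the stratum $Z$ through $b$. By \eqref{basic2} and $\delta(b)\le c$, Lemma \ref{extend} applies. So it suffices to check the Lefschetz property near each $b'\in U\setminus Z$.

Extend $V_0$ to a choice $V_0\oplus V_1$ at $b'$, with $V_1$ orthogonal to $V_0$. Let $(K'',\theta'')$ be the resulting pair. Near $b'$, the pair $(K',\theta')$ is obtained from $(K'',\theta'')$ by tensoring with $\wedge V_1^\vee$. This is a product of $\delta(b)-\delta(b')$ exterior algebras of symplectic planes. Under its symplectic form $y$, each factor is the sum of $R[y]/(y^2)$ and two trivial modules in the middle degree.

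By induction $K''[\beta+\delta(b')]$ is Lefschetz, and it lies in $\pD^{\ge-\delta(b')}$ by \eqref{basic}. By the primitive decomposition, its perverse cohomology is a sum of strings $Q\otimes R[x]/(x^{j+1})$ with $j\le\delta(b')$. In $R[x,y]/(x^{j+1},y^2)$, consider multiplication by $(x+y)^{j+1-2a}$ from degree $a$ to degree $j+1-a$. It is unitriangular for $a\ge1$, and it is multiplication by $j+1$ for $a=0$. So tensoring with one plane preserves the Lefschetz property if each $j+1$ is invertible, and it raises the largest $j$ by one. All the integers $j+1$ which occur are at most $\delta(b)$, so they are invertible.
\end{proof}

\begin{prop}\label{bounds}
In both cases of Theorem \ref{B}, each point $b$ of a stratum $i:Z\to B$ has a neighborhood with a decomposition \eqref{cliff} such that, for all $k$,
\[
\Gr_kK\in D^{\le2k},\qquad i^!\Gr_kK'\in D^{\ge2k}.
\]
\end{prop}

\begin{proof}
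Write $\delta=\delta(b)$, and suppose first that $N$ is invertible. By Lemma \ref{lef}, $\Gr_kK'[2k-2\delta]\simeq\Gr_{2\delta-k}K'$ is a summand of $K'$. So \eqref{basic2} gives $\Gr_kK'\in D^{\le2k}$ and $i^!\Gr_kK'\in D^{\ge2k+2c-2\delta}$. We conclude by \eqref{cliff} and $\delta\le c$.

Now let $M$ be a compactified Jacobian, with $G=\mathrm{Pic}^0(C/B)$. \'Etale locally on $B$ we are in the situation of Section \ref{S2}. Take for $\theta$ the class of the theta line bundle. On the orbit formed by pushforwards of line bundles on the normalization of $C_b$, it is the principal polarization of $A_b$. So \eqref{cliff} holds with $R=\BZ$.

By Theorem \ref{main}, $\Gr_kK$ is a summand of the direct image of $\Lambda$ from $H_k$, and its formation commutes with change of coefficients. The first bound follows. Over a field, Verdier duality exchanges $\Gr_kK$ and $\Gr_{2g-k}K[2g+2\beta]$, and so $i^!\Gr_kK\in D^{\ge2k+2c-2g}$. As this holds over all prime fields, it holds over every $\Lambda$. Finally, $\Gr_kK'[2\delta-2g]$ is a summand of $\Gr_{k+2g-2\delta}K$ by \eqref{cliff}. Hence $i^!\Gr_kK'\in D^{\ge2k+2c-2\delta}$.
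\end{proof}

\subsection{Vanishing of obstructions}\label{s:obstruction}
We adapt the argument of \cite[Section 3]{WWY}. We work in the stable $\infty$-category of complexes of sheaves of $\Lambda$-modules on $B$, with the perverse $t$-structure defined by the stratification.

For $U\subset B$ open, let $\mathbb G(U)$ be the simplicial abelian group of continuous maps $\Delta^\bullet\times U\to G$ over $B$. It acts on the singular simplicial set of $M_U$, naturally in $U$. Sheafifying chains on $\mathbb G(U)$ gives an algebra $\CA$ with a diagonal $\CA\to\CA\otimes\CA$. Sheafifying cochains on $M_U$ makes $K$ an $\CA$-module. The cup-product is $\CA$-linear, because the diagonal of $M_U$ is equivariant. By the exponential map, the stalk of $\mathbb G$ at $b$ is a $K(\CV_b,1)$. Hence $\CH^{-j}(\CA)=\wedge^j\CV\otimes\Lambda$.

Give $\CA$ the filtration $\CA_k=\tau_{\le k}\CA$. We have $D^{\le j}\otimes\pD^{\le k}\subset\pD^{\le j+k}$. So the filtered objects $X_\bullet$ with $X_k\in\pD^{\le k+\beta}$ for all $k$ form a coreflective subcategory which is stable under $\CA_\bullet\otimes-$. It follows that $P_\bullet K$ is an $\CA_\bullet$-module. Moreover, if $X_\bullet$ is a module in this subcategory, every $\CA$-linear map $\mathrm{colim}\,X_\bullet\to K$ lifts to $X_\bullet\to P_\bullet K$.

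\begin{prop}\label{lift}
Let $X_\bullet$ be an $\CA_\bullet$-module with a finite filtration. Assume that $\mathrm{gr}_kX$ is constructible for the stratification and lies in $D^{\le2k}$. Then every $\CA$-linear map $\mathrm{colim}\,X_\bullet\to K$ lifts to a filtered map $X_\bullet\to P_\bullet K$.
\end{prop}

\begin{proof}
For $e\gg0$ we have $X_k\in\pD^{\le k+e+\beta}$ for all $k$. So there is an $\CA_\bullet$-linear lift $X_\bullet\to P_{\bullet+e}K$. The obstruction to replacing $e$ by $e-1$ lies in $H^0(B,\mathcal E)$, where
\[
\mathcal E=R\CH om_{\mathrm{gr}\CA}(\mathrm{gr}_\bullet X,\ \Gr_{\bullet+e}K).
\]
We show that $i^!\mathcal E\in D^{\ge2e}$ for every stratum $i:Z\to B$. Then $H^0(B,\mathcal E)=0$ for $e\ge1$, and the proposition follows.

We have $i^!\mathcal E=R\CH om_{i^*\mathrm{gr}\CA}(i^*\mathrm{gr}_\bullet X,i^!\Gr_{\bullet+e}K)$, and all three objects are locally constant on $Z$. So the stalk at $b\in Z$ is
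\[
R\Hom_E\big((\mathrm{gr}_\bullet X)_b,\ Y_{\bullet+e}\big),\qquad E=(\mathrm{gr}\CA)_b,\quad Y=(i^!\Gr_\bullet K)_b.
\]
The weight $-j$ part of $E$ has cohomology only in degree $-j$. So $E$ is formal: it is the exterior algebra on $\CV_b\otimes\Lambda$, with generators of degree and weight $-1$. Call a graded module $T$ \emph{small} if $T_k\in D^{\le2k}$ for all $k$. Extend a basis of $V_0$ by elements $w_1,\dots,w_t$ to a basis of $\CV_b\otimes R$. Let $E_a\subset E$ be generated by $V_0,w_1,\dots,w_a$. We prove by induction on $a$ that
\[
R\Hom_{E_a}(T,Y_{\bullet+e})\in D^{\ge2e}\quad\text{for every small $E_a$-module $T$}.
\]

Put $Y'=(i^!\Gr_\bullet K')_b$. By \eqref{cliff}, the projection $Y\to Y'$ induces an equivalence of $E_0$-modules $Y\simeq\Hom_\Lambda(E_0,Y')$. Hence
\[
R\Hom_{E_0}(T,Y_{\bullet+e})=\prod_kR\Hom_\Lambda(T_k,Y'_{k+e}),
\]
which lies in $D^{\ge2e}$ by Proposition \ref{bounds}.

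For $a\ge1$, resolve $T$ by the normalized bar construction of $E_a$ relative to $E_{a-1}$. Since $E_a/E_{a-1}=E_{a-1}w_a$, the $j$-th term is induced from the $E_{a-1}$-module $w_a^{\otimes j}\otimes T[j]$. This is $T$ with degrees lowered by $2j$ and weights lowered by $j$, so it is small. The induction step follows, since $D^{\ge2e}$ is closed under extensions and limits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The cohomology sheaves of $\CA$ are flat, so $\CA_\bullet\otimes\CA_\bullet=\tau_{\le\bullet}(\CA\otimes\CA)$. Through the diagonal, $X_\bullet=P_\bullet K\otimes P_\bullet K$ is therefore an $\CA_\bullet$-module. Its graded piece $\bigoplus_{k+l=m}\Gr_kK\otimes\Gr_lK$ lies in $D^{\le2m}$ by Proposition \ref{bounds}. Applying Proposition \ref{lift} to the cup-product proves (i).

For (ii), a cocycle of degree $2m$ on the nerve of $[M/G]$ pulls back to the Borel construction of $\mathbb G(U)$ acting on $M_U$, naturally in $U$. This gives an $\CA$-linear map $\Lambda[-2m]\to K$ from the trivial module. We place its source in filtration degree $m$ and apply Proposition \ref{lift}.
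\end{proof}

\subsection{A counterexample at the prime 2}\label{s:enriques}
Let $\pi:M\to\mathbb P^1$ be an elliptic Enriques surface with smooth half-fibers. It is a Ng\^o fibration for the identity component of the N\'eron model of its Jacobian. Take $\Lambda=\BF_2$, and let $U\subset\mathbb P^1$ be the locus where $\pi$ is smooth.

Let $x\in H^1(M,\BF_2)$ be the class of the K3 cover. It vanishes on smooth fibers, because $\omega_M$ is trivial on them. The cone of $P_0K\to K$ has costalks in degrees $\ge2$ at the points outside $U$, so its $H^1$ injects into its $H^1$ over $U$. Hence $x\in P_0H^1$.

The stalks of $P_0K$ lie in degrees $\le1$, so $H^2_c(U,\BF_2)$ surjects onto $H^2(\mathbb P^1,P_0K)$. Thus $P_0H^2$ is spanned by the class of a fiber, which is zero because there is a double fiber. But $x^2=\mathrm{Sq}^1x$ is the reduction of the torsion class in $H^2(M,\BZ)=\BZ^{10}\oplus\BZ/2$, which is nonzero. So $P_0\cup P_0\not\subset P_0$.

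\section{Removing the Fourier vanishing}\label{S4}

\subsection{Overview}
We prove Theorem \ref{C}. The idea is to factor the Fourier transform, in the manner of Birkhoff, with respect to the degree filtrations of $M$ and $M^\vee$.

Take $\Lambda=\BQ$ and put $K^\vee=R\pi^\vee_*\BQ$. A morphism $F\to F'[2d]$ is said to have degree $d$, and we allow finite sums of morphisms of different degrees. An invertible morphism $u$ transports a product $\nu$ to $u\cdot\nu=u\circ\nu\circ(u^{-1}\otimes u^{-1})$. Let $\mu$ be the cup-product of $K$. We use only the following consequences of dualizability, none of which involves (FV).
\begin{enumerate}
\item[(1)] The Fourier transform $\FF:K^\vee\to K$ is invertible \cite[Lemma 2.3]{MSY}. On a general fiber it is the classical transform, which sends $H^{2g-k}$ to $H^k$.
\item[(2)] We have $\mu=\FF\cdot\FC$, where the convolution $\FC$ has components only in degrees $\ge-g$ \cite[Section 2.5.3]{MSY}.
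\item[(3)] Every simple summand of $K$ has support $B$.
\end{enumerate}

\subsection{Factorization}
By the decomposition theorem, we can choose splittings $K=\bigoplus K_k$ and $K^\vee=\bigoplus K_k^\vee$, with $K_k[k+\beta]$ and $K_k^\vee[k+\beta]$ perverse and semisimple. A component of degree $d$ from a $k$-th summand to an $m$-th summand is an element of $\mathrm{Ext}^{2d+k-m}$ between perverse sheaves. We call $2d+k-m$ its \emph{level}. Levels are nonnegative, bounded, and additive under composition.

By (1), the level zero part $\FF^0$ of $\FF$ is invertible, and
\[
\FF=u\circ\FF^0,\qquad u=1+(\text{terms of positive level}).
\]
By (3), a level zero component which vanishes generically is zero. So, by (1), $\FF^0$ is a sum of isomorphisms $K^\vee_{2g-k}\to K_k[2k-2g]$.

Define the \emph{dual degree} of a component $K_k\to K_m[2d]$ to be $d'=d+k-m$. Define that of a component $K_k\otimes K_l\to K_m[2d]$ to be $d'=d+k+l-m$. Dual degrees are additive under composition.

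\begin{lem}\label{birk}
We can write $u=u_1u_2$, where $u_1-1$ and $u_2-1$ have positive level, all components of $u_1-1$ have $d>0$, and all components of $u_2$ have $d'\ge0$.
\end{lem}

\begin{proof}
Suppose that such $u_1,u_2$ have been found with $u-u_1u_2$ of level $\ge j$, starting from $u_1=u_2=1$ and $j=1$. A component of level $j$ has $d+d'=j>0$. If $d'\ge0$, we add it to $u_2$. Otherwise $d>0$, and we add it to $u_1$. The new difference has level $\ge j+1$. The process stops because levels are bounded.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
Under $\FF^0$, a component of $\FC$ of degree $e$ becomes a sum of components $K_k\otimes K_l\to K_m[2d]$ with
\[
d=e+(m-g)-(k-g)-(l-g),\qquad\text{that is,}\quad d'=e+g.
\]
By (2), the product $u^{-1}\cdot\mu=\FF^0\cdot\FC$ thus has only components with $d'\ge0$. The same holds for $u_2$ and $u_2^{-1}$, and therefore for
\[
u_1^{-1}\cdot\mu=u_2\cdot(u^{-1}\cdot\mu).
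\]
Now $\mu$ has degree zero and $u_1-1$ has positive degrees, so the degree zero part of $u_1^{-1}\cdot\mu$ is $\mu$ itself. Hence every nonzero component $K_k\otimes K_l\to K_m$ of $\mu$ satisfies $k+l-m\ge0$. This proves (i).

For (ii), put $a=i+2g-2k$ and
\[
W=\FF^0\big(H^{\ge a}(M^\vee,\BQ)\big)=\bigoplus_{j+2g-2m\ge a}H^j(B,K_m).
\]
A component of dual degree $d'$ changes $j-2m$ by $2d'$. So $u_2W=W$, and $\FF(H^{\ge a}(M^\vee,\BQ))=u_1W$. The operator $u_1$ does not change the lowest degree term of a class, and $W$ is graded. The image in (ii) is therefore
\[
W\cap H^i(M,\BQ)=\bigoplus_{m\le k}H^i(B,K_m)=P_kH^i(M,\BQ),
\]
as claimed.\qed

\end{document}
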